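\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Ca}{\mathsf{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Gam}{\operatorname{Gamma}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
We compute the transition probabilities of the KPZ equation on a dense class of initial data. For the stochastic heat equation started from finitely many delta masses and observed at finitely many points, the joint Laplace transform is an absolutely convergent series of contour integrals of Gamma functions, once time exceeds a constant multiple of the diameters of the two sets of points. The same series holds at every positive time for arbitrary positive combinations of O'Connell-Yor partition functions, and a limit within this family reaches all compactly supported initial data.

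The terms of the series are indexed by Bethe strings of complex length. We prove convergence by a Coulomb gas estimate, and we identify the sum without using moments, by averaging it against a complete family of initial data for which it collapses to a Fredholm determinant.
\end{abstract}

\title{Transition probabilities for the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Kardar-Parisi-Zhang (KPZ) equation at a fixed, finite time. Its solution is the logarithm of the solution to the stochastic heat equation
\[
\partial_t Z=\tfrac12\partial_y^2Z+\xi Z,
\]
where $\xi$ is space-time white noise. Let $Z_t(x,y)$ be the solution started from a delta mass at $x$. For measures $f$ and $g$, the quantity
\begin{equation}\label{LF}
\EE\exp\Big(-\iint f(dx)\,Z_t(x,y)\,g(dy)\Big)
\end{equation}
is the Laplace functional of the solution started from $f$, tested against $g$. It encodes the transition probabilities of the KPZ equation.

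The moments of $Z_t$ solve the attractive delta Bose gas, and the Plancherel theorem for that system \cite{HO} computes them for general $f$ and $g$. They grow too quickly to be summed to \eqref{LF}. Borodin-Corwin-Petrov-Sasamoto \cite{BCPS} proved a Plancherel theorem for the $q$-Boson system, a regularization in which the moments do determine the distribution. One of their aims was a rigorous version of the replica computations for the KPZ equation with general initial data. Since then the long time limit has been solved for general data \cite{MQR,QS,Vir}. At finite time, the published rigorous formulas that we know of concern a single observation point and a short list of initial data.

Here we give a formula for \eqref{LF} in which $f$ and $g$ both have arbitrarily many free parameters.

\subsection{Main results}

Fix $t>0$ and set
\[
\Z(x,y)=e^{t/24}Z_t(x,-y).
\]
For tuples $A,B$ of $\ell$ complex numbers and a function $G$, write
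\[
\Ca(A,B)=\det\Big[\frac1{A_i-B_j}\Big]_{i,j=1}^\ell,\quad
\br{A,B}=\prod_{i,j}\Gamma(1+A_i-B_j),\quad
G(A)=\prod_iG(A_i),\quad
[dA]=\frac1{\ell!}\prod_i\frac{dA_i}{2\pi\ii}.
\]
We extend the bracket multiplicatively to formal differences of tuples:
\[
\br{B\ominus A,\,B'\ominus A'}=\frac{\br{B,B'}\br{A,A'}}{\br{B,A'}\br{A,B'}}.
\]
Let $\St=\{\zeta:|\re\zeta|<1/8\}$. All contours are vertical lines in $\St$, oriented upward.

\begin{definition}\label{maindef}
Let $\G=(G_1,\dots,G_m)$ be a list of functions on $\St$. For $w,z\in\St^\ell$ with $\re w_i>\re z_j$ for all $i,j$, put $\gamma^0=w$, $\gamma^m=z$ and
\begin{equation}\label{X}
X_\G(w,z)=\int[d\gamma^1]\cdots[d\gamma^{m-1}]\;\prod_{a=1}^m\Ca(\gamma^{a-1},\gamma^a)\frac{G_a(\gamma^a)}{G_a(\gamma^{a-1})}\prod_{1\le a<a'\le m}\br{\nu_a,\nu_{a'}},
\end{equation}
where $\nu_a=\gamma^a\ominus\gamma^{a-1}$, and the real parts decrease from $w$ through $\gamma^1,\dots,\gamma^{m-1}$ to $z$. For the lists used below, $X_\G$ extends meromorphically to $\St^{2\ell}$, with poles only at $w_i=z_j$. Proposition \ref{conn} gives the extension explicitly. For two lists $\G,\G'$ and $0<\delta<1/8$ set
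\begin{equation}\label{V}
V(\G,\G')=1+\sum_{\ell\ge1}(-1)^\ell\int_{\re w_i=-\delta}[dw]\int_{\re z_i=\delta}[dz]\;\frac{X_\G(w,z)\,X_{\G'}(w,z)}{\br{z\ominus w,\,z\ominus w}}\prod_{i=1}^\ell e^{t(z_i^3-w_i^3)/6}.
\end{equation}
\end{definition}

Below, $\delta_0(m,n)=c_0\max(m,n)^{-4}$, where $c_0$ is a small absolute constant.

\begin{theorem}[Section \ref{wedgesec} below]\label{wedge}
Let $x_1>\dots>x_m=0$ and $y_1>\dots>y_n=0$, and let $u_a,v_b>0$. Suppose that $0<\delta\le\delta_0(m,n)$ and $t\delta>x_1+y_1$. Then
\[
\EE\exp\Big(-\sum_{a=1}^m\sum_{b=1}^nu_av_b\,\Z(x_a,y_b)\Big)=V(\G,\G'),\qquad
G_a(\zeta)=u_a^\zeta e^{x_a\zeta^2/2},\quad G'_b(\zeta)=v_b^\zeta e^{y_b\zeta^2/2}.
\]
The $\ell$-th term of the series is bounded by $Ce^{-c\ell^{5/3}}$.
\end{theorem}

The normalization $x_m=y_n=0$ costs nothing. By the translation and shear invariance of white noise, shifting all sources or all observation points changes the law of $Z_t$ only by a deterministic factor $e^{c(x-y)+c'}$, which is absorbed by the weights. Thus the theorem gives the joint law at any $n$ points of the KPZ equation started from any $m$ narrow wedges, provided that $t>(D+D')/\delta_0$, where $D,D'$ are the diameters of the two sets of points. This includes the long time regime $D,D'=O(t^{2/3})$.

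Our second result has no restriction on $t$. Fix $\alpha>1$, and let $B_1,B_2,\dots$ be independent standard Brownian motions with drift $-\alpha$, started at $0$. Define random measures on $[0,\infty)$ by $f_0=\delta_0$ and
\[
f_k(dx)=\Big(\int_{0=s_{k+1}<s_k<\dots<s_2<s_1=x}\exp\Big(\sum_{i=1}^k\big(B_i(s_i)-B_i(s_{i+1})\big)\Big)\,ds_2\cdots ds_k\Big)dx .
\]
These are O'Connell-Yor partition functions \cite{OY}, and $f_1=e^{B_1(x)}dx$ is the half-Brownian initial data. Let $(f'_k)$ be an independent copy of $(f_k)$. Both are independent of $\xi$.

\begin{theorem}[Section \ref{linesec} below]\label{lines}
Let $t>0$, $u_a,v_b>0$ and $0<\delta\le\delta_0(m,n)$. Put $f=\sum_{a=1}^mu_af_{m-a}$ and $g=\sum_{b=1}^nv_bf'_{n-b}$. Then
\[
\EE\exp\Big(-\iint f(dx)\,g(dy)\,\Z(x,y)\Big)=V(\G,\G'),
\]
where $G_a(\zeta)=u_a^\zeta\,\Gamma(\alpha-\zeta)^{m-a}$ and $G'_b(\zeta)=v_b^\zeta\,\Gamma(\alpha-\zeta)^{n-b}$. The series converges absolutely. The identity also holds when some weights vanish, if the corresponding functions are deleted from the lists.
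\end{theorem}

As $\alpha\to\infty$, a suitable multiple of $f_k$ approaches the delta mass at $k/\alpha$. This gives a formula for arbitrary data. Let $\psi=\Gamma'/\Gamma$.

\begin{corollary}[Section \ref{wedgesec} below]\label{general}
Let $t>0$, and let $f,g$ be nonzero finite measures on a compact subset of $[0,\infty)$. Let $\G^\alpha$ list, in decreasing order of $k$, the functions
\[
\Big(e^{k\psi(\alpha)}f\big([\tfrac k\alpha,\tfrac{k+1}\alpha)\big)\Big)^\zeta\,\Gamma(\alpha-\zeta)^k
\]
for which the weight is nonzero, and define $\G'^\alpha$ from $g$ in the same way. Then, with $\delta=\delta(\alpha)$ small,
\[
\EE\exp\Big(-\iint f(dx)\,g(dy)\,\Z(x,y)\Big)=\lim_{\alpha\to\infty}V(\G^\alpha,\G'^\alpha).
\]
\end{corollary}

\begin{remark}
For deterministic data with $t\delta_0\le x_1+y_1$, and for deterministic data with infinite support, we obtain only the limit in Corollary \ref{general}, and not a single convergent series. For small $t$ the integrals in \eqref{V} with Gaussian $G_a$ need not converge on vertical lines in $\St$. We do not treat several times.
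\end{remark}

\subsection{Motivations}

\subsubsection{The replica method}
Expanding \eqref{LF} in moments and applying the Bethe ansatz gives a divergent sum over $\ell$ strings of integer lengths. Replica computations \cite{CDR,Dot,CLD} replace each sum over a length by a contour integral. This requires the overlap of the initial data with a Bethe state to be continued to complex lengths, and there is a separate guess for each choice of data. In \eqref{V}, the pair $(w_i,z_i)$ is a string of complex length $z_i-w_i$, and $X_\G(w,z)/\Ca(w,z)$ plays the part of the continued overlap. Our results say that this one continuation gives the true distribution for all the data above.

\subsubsection{Earlier formulas}
The Cauchy identity for sines reads
\begin{equation}\label{trig}
\det\Big[\frac{\pi}{\sin\pi(w_i-z_j)}\Big]=\frac{\Ca(w,z)}{\br{z\ominus w,z\ominus w}}.
\end{equation}
For $m=n=1$, it turns \eqref{V} into the Fredholm series
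\begin{equation}\label{Fred}
\D[G]=1+\sum_{\ell\ge1}\int_{\re w_i=-\delta}[dw]\int_{\re z_i=\delta}[dz]\;\Ca(z,w)\det\Big[\frac{\pi}{\sin\pi(w_i-z_j)}\Big]\frac{G(z)}{G(w)}
\end{equation}
with $G(\zeta)=(u_1v_1)^\zeta e^{t\zeta^3/6}$. This is the narrow wedge formula of \cite{ACQ,SS,CDR,Dot}. Formulas of the same type are known for half-Brownian, spiked and stationary data \cite{CQ,BCF,BCFV}. They cover a single measure $f_k$, but not sums with prescribed weights.

For several points, there are non-rigorous two-point formulas for the KPZ equation \cite{PS,ISS}, and the predictions of \cite{CQR} for general data at long times. Rigorous two-point formulas with one source were found for the log-gamma polymer \cite{NZ} and the six-vertex model \cite{Dim}. In those works, convergence of the series in the presence of cross terms is the main difficulty.

\subsubsection{The KPZ fixed point}
Matetski-Quastel-Remenik \cite{MQR} computed the transition probabilities of the long time limit; see \cite{Rah} for a recent contour integral form. Their formula has one kernel for the initial data and one for the test function. Formula \eqref{V} has the same shape, and the brackets are the finite time correction. Each bracket of two differences tends to $1$ when the variables are of order $t^{-1/3}\to0$.

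\subsubsection{Sources of the method}
We use the Whittaker function theory of the log-gamma polymer \cite{COSZ,OSZ}. The plan of determining a functional from its averages over solvable random data is due to Vir\'ag \cite{Vir}, who applied it to the long time limit. Lemma \ref{burke} is a form of the Burke property \cite{OY,Sep}. The weights in Definition \ref{gammadef} are partition functions of the strict-weak polymer \cite{CSS,OO}.

\subsection{Notation}
We write $|A|=\sum_iA_i$. The variable $\Gam(s)$ has density $x^{s-1}e^{-x}/\Gamma(s)$. The constants $c,C>0$ may change from line to line, and do not depend on $\ell$ unless this is indicated.

\subsection{Outline}
Section \ref{sec2} continues $X_\G$ and proves that \eqref{V} converges. Section \ref{sec3} introduces random weights over which $X_\G$ averages to a product, and shows that their laws form a complete family. Section \ref{sec4} proves a Fredholm determinant formula for the KPZ equation with these weights. Section \ref{sec5} deduces the main results. Section \ref{app} (Appendix) records the convergence of the log-gamma polymer to the stochastic heat equation.

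\section{Convergence of the series}\label{sec2}

\begin{definition}
A list $\G$ is \emph{admissible with width $L$} if $G_a=u_a^\zeta H_a$ with $u_a>0$, where the $H_a$ are holomorphic on $\St$ and satisfy, for $y=\im\zeta$ and some constant $C$,
\[
C^{-1}e^{-Ly^2/2}\le|H_a(\zeta)|\le C,\qquad \Big|\frac{H_a(\zeta)}{H_{a'}(\zeta)}\Big|\le\frac C{1+y^2}\quad(a<a').
\]
\end{definition}

The list $\G$ in Theorem \ref{wedge} is admissible with width $x_1$. The lists in Theorem \ref{lines} are admissible with every positive width, since $|\Gamma|$ decays exponentially on vertical lines. Multiplying $G_a$ by a constant does not change $X_\G$.

\subsection{The brackets}
For a difference $\nu=B\ominus A$ and $k>0$, let
\[
p_\nu(k)=\sum\pm\cosh(k\re\zeta)\,e^{\ii k\im\zeta},\qquad q_\nu(k)=\sum\pm\sinh(k\re\zeta)\,e^{\ii k\im\zeta}.
\]
The sums run over the points $\zeta$ of $B$, with a plus sign, and of $A$, with a minus sign. Put $\kappa(k)=1/(k(e^k-1))$.

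\begin{lemma}\label{brlem}
Let $\gamma^0=w,\gamma^1,\dots,\gamma^m=z$ lie in $\St^\ell$, and let $\nu=z\ominus w$. Then
\[
\prod_{a<a'}|\br{\nu_a,\nu_{a'}}|\le|\br{\nu,\nu}|^{1/2}\exp\Big(m^2\sum_{a=1}^m\int_0^\infty\kappa\,|q_{\nu_a}|^2\,dk\Big).
\]
In particular, the left-hand side is at most $C_{m,\ell}|\br{\nu,\nu}|^{1/2}$.
\end{lemma}

\begin{proof}
Malmst\'en's formula states that
\[
\log\Gamma(1+\zeta)=\int_0^\infty\big(\kappa(k)(e^{-k\zeta}-1)+\zeta e^{-k}/k\big)\,dk .
\]
The constant and linear terms cancel in a bracket of two differences. Hence
\[
\log|\br{\nu,\nu'}|=\int_0^\infty\kappa\,\re\big[(\bar p_\nu-\bar q_\nu)(p_{\nu'}+q_{\nu'})\big]\,dk.
\]
Write $p_a,q_a$ for $p_{\nu_a},q_{\nu_a}$, so that $p_\nu=\sum p_a$ and $q_\nu=\sum q_a$. Then $\sum_{a<a'}\log|\br{\nu_a,\nu_{a'}}|-\frac12\log|\br{\nu,\nu}|$ is the integral against $\kappa$ of
\[
-\tfrac12\sum_a|p_a|^2+\tfrac12\sum_a|q_a|^2+\sum_{a<a'}\re\big(\bar p_aq_{a'}-\bar q_ap_{a'}\big).
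\]
The last sum is at most $\sum_a|p_a|\cdot\sum_a|q_a|\le\frac12\sum|p_a|^2+\frac12m^2\sum|q_a|^2$. This proves the first claim. The second follows from $|q_a|\le2\ell\sinh(k/8)$.
\end{proof}

\subsection{Analytic continuation}
We start with a single string.

\begin{lemma}\label{scalar}
Let $h$ be holomorphic on $\St^{m-1}$, with $|h|\le K\prod_a(1+|\zeta_a|)^{-2}$. Put $\zeta_0=w$, $\zeta_m=z$ and
\[
I(w,z)=\int\prod_{a=1}^{m-1}\frac{d\zeta_a}{2\pi\ii}\;h(\zeta_1,\dots,\zeta_{m-1})\prod_{a=1}^m\frac1{\zeta_{a-1}-\zeta_a},\qquad\re\zeta_0>\dots>\re\zeta_m.
\]
Then $P=(w-z)I$ extends holomorphically to $\St^2$, it is $O(K)$ on smaller strips, and $P(w,w)=h(w,\dots,w)$. For $\re w<\re z$ we have
\[
I=\sum_{\emptyset\ne J\subset\{1,\dots,m\}}I_J.
\]
Here $I_J$ is obtained by setting $\zeta_{a-1}=\zeta_a$ for $a\notin J$, keeping only the factors with $a\in J$, and integrating the $|J|-1$ free variables over lines whose real parts increase from $\re w$ to $\re z$.
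\end{lemma}

\begin{proof}
The case $m=1$ is trivial. For $m>1$, let $P'(w,\zeta)$ be the function given by the case $m-1$, applied to $h(\cdot,\zeta)$. It is $O(K(1+|\zeta|)^{-2})$, and
\[
P(w,z)=\int\frac{d\zeta}{2\pi\ii}\frac{P'(w,\zeta)}{w-\zeta}+\int\frac{d\zeta}{2\pi\ii}\frac{P'(w,\zeta)}{\zeta-z}.
\]
The first line lies to the left of $w$ and the second to the right of $z$. They can be moved independently, which gives the extension and the bound. At $z=w$ the sum is $P'(w,w)$, by the residue theorem. For $\re w<\re z$, we move both lines to a line between $w$ and $z$ and obtain
\[
I(w,z)=\frac{P'(w,w)}{w-z}+\frac{P'(w,z)}{w-z}+\int\frac{d\zeta}{2\pi\ii}\,\frac{P'(w,\zeta)}{w-\zeta}\,\frac1{\zeta-z}.
\]
By induction, these three terms account for $J=\{m\}$, for the sets with $m\notin J$, and for the remaining sets.
\end{proof}

We call the indices in $J$ the \emph{active links} of the string. Cutting $\ell$ strings at their active links leaves the following data, which we call a \emph{diagram}:
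\begin{itemize}
\item a label in $\{1,\dots,m\}$ for each $w_i$ (its first active link) and each $z_j$ (its last active link);
\item for each $a<a'$, a number $k_{aa'}\ge0$ of integration variables of type $(a,a')$.
\end{itemize}
Let $A^a$ consist of the $w_i$ with label $a$ and the variables of types $(\cdot,a)$. Let $B^a$ consist of the $z_j$ with label $a$ and the variables of types $(a,\cdot)$. We require that $A^a$ and $B^a$ have the same size.

\begin{proposition}\label{conn}
Let $\G$ be admissible. Then $\prod_{i,j}(w_i-z_j)X_\G(w,z)$ extends holomorphically to $\St^{2\ell}$. Locally in $(w,z)$, it is bounded by a constant times a power of $\sum_a(u_a+u_a^{-1})$. If $\re w_i<\re z_j$ for all $i,j$, then
\begin{equation}\label{connform}
X_\G(w,z)=\sum_{\rm diagrams}\frac{\pm1}{\prod k_{aa'}!}\int\prod_{a=1}^m\Ca(A^a,B^a)\frac{G_a(B^a)}{G_a(A^a)}\prod_{a<a'}\br{B^a\ominus A^a,\,B^{a'}\ominus A^{a'}}.
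\end{equation}
Each variable of type $(a,\cdot)$ is integrated against $d\zeta/2\pi\ii$ over $\re\zeta=\delta_a$, where $\max\re w_i<\delta_1<\dots<\delta_{m-1}<\min\re z_j$. The sign depends only on the diagram.
\end{proposition}

\begin{proof}
Let $h$ be the integrand of \eqref{X} without the determinants. It is holomorphic, and symmetric in each $\gamma^a$. By Lemma \ref{brlem} and admissibility, it decays like $\prod(1+|\gamma^a_i|)^{-2}$. Expanding the determinants and using the symmetry gives
\[
X_\G=\sum_{\sigma\in S_\ell}\operatorname{sgn}(\sigma)\int h\;\prod_{i=1}^\ell\Big(\prod_{a=1}^m\frac1{\gamma_i^{a-1}-\gamma_i^a}\prod_{a=1}^{m-1}\frac{d\gamma_i^a}{2\pi\ii}\Big),\qquad\gamma_i^m=z_{\sigma(i)}.
\]
Apply Lemma \ref{scalar} to each $i$ in turn. This gives the extension, the bound, and a sum over $\sigma$ and nonempty sets $J_1,\dots,J_\ell$.

Now group the terms by their diagram. Inactive links cancel from $\nu_a$ and from $G_a(\gamma^a)/G_a(\gamma^{a-1})$, so the value of $h$ depends only on the diagram. A term is recovered from its diagram by choosing a bijection $A^a\to B^a$ for each $a$. Each term arises $\prod k_{aa'}!$ times in this way, by relabeling the integration variables. Up to a fixed sign, $\operatorname{sgn}(\sigma)$ is the product of the signs of the bijections. Summing over the bijections produces the determinants.
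\end{proof}

\subsection{The Coulomb gas estimate}
Fix $\delta$ and put $d=2\delta/m$. For a tuple $Y$ on a vertical line, with imaginary parts $y_i$, let
\[
R(Y)=\sum_{i,j}\frac{d^2}{d^2+(y_i-y_j)^2}=d\int_0^\infty e^{-dk}\,|\rho_Y(k)|^2\,dk,\qquad\rho_Y(k)=\sum_ie^{\ii ky_i}.
\]

\begin{proposition}\label{bound}
Let $\G$ be admissible with width $L$, and let $\delta\le c_0m^{-4}$. For $\re w_i=-\delta$ and $\re z_i=\delta$,
\[
|X_\G(w,z)|\le C^\ell(1+|u|)^{2\delta\ell}\,|\br{z\ominus w,z\ominus w}|^{1/2}\exp\Big(\frac L2\sum_i(\im w_i)^2-\frac{R(w)}{8m}\Big).
\]
The constant $C$ depends only on $m$, $\delta$ and the constant of admissibility.
\end{proposition}

\begin{proof}
Take $\delta_a=-\delta+ad$ in \eqref{connform}. There are at most $C^\ell$ diagrams. Fix one. A \emph{class} is the set of all $w_i$ with a given label, or of all $z_j$ with a given label, or of all variables of a given type. Each class lies on one vertical line. We will show that the determinants gain a constant multiple of $\sum_YR(Y)$, summed over classes, and that the brackets lose only $O(\delta)$ times this sum.

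The line $\re\zeta=s:=\delta_a-d/2$ separates $A=A^a$ from $B=B^a$, and lies at distance at least $d/2$ from both. Write
\[
\frac1{B_j-A_i}=\int_0^\infty e^{r(A_i-s)}e^{-r(B_j-s)}\,dr.
\]
The Cauchy-Schwarz inequality for Gram determinants gives
\[
|\Ca(A,B)|^2\le\det\Big[\frac1{2s-A_i-\bar A_j}\Big]\det\Big[\frac1{B_i+\bar B_j-2s}\Big].
\]
The first determinant equals
\[
\prod_i\frac1{2(s-\re A_i)}\prod_{i<j}\frac{|A_i-A_j|^2}{|2s-A_i-\bar A_j|^2}.
\]
Each ratio is at most $1$. For two points of one class at distance $y$, it is at most $y^2/(y^2+d^2)\le\exp(-d^2/(d^2+y^2))$. The second determinant is treated in the same way. Every class lies in some $A^a$ or $B^a$, so
\begin{equation}\label{gain}
\prod_a|\Ca(A^a,B^a)|\le C^\ell\exp\Big(-\frac14\sum_YR(Y)\Big).
\end{equation}

Next, each link involves at most $2m$ classes, and each class is involved in at most two links. Therefore
\[
\sum_a|q_{\nu_a}|^2\le4m\sinh^2(\delta k)\sum_Y|\rho_Y|^2.
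\]
Also $\kappa(k)\sinh^2(\delta k)\le C_1\delta^2e^{-k/2}\le C_1\delta^2e^{-dk}$, with $C_1$ absolute. The exponent in Lemma \ref{brlem} is thus at most $2C_1m^4\delta\sum_YR(Y)$. If $c_0$ is small, this uses at most half of the exponent in \eqref{gain}. The tuple $w$ is a union of at most $m$ classes, and $R$ is a nonnegative quadratic form in $\rho$, so $\sum_YR(Y)\ge R(w)/m$.

It remains to bound the factors $G_a$. The weight $u_a$ appears with exponent $|B^a|-|A^a|$. The real parts of these exponents are nonnegative and sum to $2\delta\ell$. Each $w_i$ carries a factor $1/H_a$ and each $z_j$ a factor $H_a$. Each integration variable carries a factor $H_a/H_{a'}$ with $a<a'$, which is integrable. The claim follows.
\end{proof}

\begin{corollary}\label{conv}
Let $\G,\G'$ be admissible, with lengths $m,n$, weights $u,v$ and widths $L,L'$. Suppose that $\delta\le\delta_0(m,n)$ and $t\delta>L+L'$.
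\begin{enumerate}
\item The integral of the modulus of the $\ell$-th integrand in \eqref{V} is at most
\[
C^\ell(1+|u|+|v|)^{4\delta\ell}e^{-c\ell^{5/3}}.
\]
Consequently $|V|\le\exp\big(C\log^{5/2}(2+|u|+|v|)\big)$, and $V$ is continuous in $(u,v)$.
\item The terms of \eqref{V} do not depend on the choice of $\delta$ in this range.
\item As some of the weights tend to $0$, with at least one weight in each list staying fixed, $V$ tends to the series with the corresponding functions deleted.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $y_i=\im w_i$, $y_i'=\im z_i$ and $\eta=(t\delta-L-L')/2$. We have $|e^{-tw_i^3/6}|\le Ce^{-t\delta y_i^2/2}$, and likewise for $e^{tz_i^3/6}$. By Proposition \ref{bound}, the integrand is at most
\[
C^\ell(1+|u|+|v|)^{4\delta\ell}\exp\Big(-\eta\sum_i(y_i^2+y_i'^2)-\frac{R(w)}{8m}\Big).
\]
If $\sum y_i^2\le\ell^{5/3}/2$, then half of the $y_i$ lie in $[-\ell^{1/3},\ell^{1/3}]$. Cutting this interval into pieces of length $d$ shows that $R(w)\ge c\ell^{5/3}$. So in all cases $\frac\eta2\sum y_i^2+R(w)/8m\ge c\ell^{5/3}$, which proves (1).

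For (2), use Cauchy's theorem. While the contours move, \eqref{connform} and the last statement of Lemma \ref{brlem} give a Gaussian bound on the integrand. For (3), the diagrams with $A^a\neq\emptyset$ carry a power of $u_a$ with positive real part. The other diagrams are those of the shorter list. Dominated convergence applies by (1).
\end{proof}

\section{Gamma distributed weights}\label{sec3}

\subsection{Log-gamma columns}
Fix a number $N$ of rows, with real parameters $a_1,\dots,a_N$. Let $S$ be the $N\times N$ matrix with ones just above the diagonal and zeros elsewhere. A \emph{column with parameter} $\alpha>\max a_i$ is the random matrix
\[
Q=(A-S)^{-1},\qquad A=\operatorname{diag}(A_1,\dots,A_N),\qquad A_i\sim\Gam(\alpha-a_i)\ \text{ independent}.
\]
Thus $Q_{ij}=1/(A_i\cdots A_j)$ for $i\le j$. The entries of a product of independent columns are the partition functions of the log-gamma polymer \cite{Sep}. We write $e_1$ for the first basis row vector and $e_N$ for the last basis column vector.

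\begin{lemma}\label{burke}
Let $Q_A,Q_B$ be columns with parameters $\alpha<\beta$, and let $X\sim\Gam(\beta-\alpha)$, all independent. There are independent columns $Q_{A'},Q_{B'}$ with parameters $\alpha,\beta$, which are functions of these variables, such that
\[
Q_AQ_B=Q_{B'}Q_{A'},\qquad(Xe_1Q_A+e_1)\,Q_B=e_1Q_{A'}.
\]
\end{lemma}

\begin{proof}
Set $X_1=X$ and, recursively,
\[
B'_i=A_i+X_i,\qquad A'_i=A_iB_i/B'_i,\qquad X_{i+1}=X_iB_i/B'_i.
\]
By the beta-gamma algebra, $(A'_i,B'_i,X_{i+1})$ has the same law as $(A_i,B_i,X_i)$. By induction, $A'$ and $B'$ are independent with the stated laws. We have $A_iB_i=A_i'B_i'$ and $B_i+A_{i+1}=A'_i+B'_{i+1}$. Hence $(B-S)(A-S)=(A'-S)(B'-S)$, which is the first identity. It gives
\[
Q_{A'}=(B'-S)Q_AQ_B=\big(\operatorname{diag}(X_i)\,Q_A+1\big)Q_B,
\]
and the first row of this is the second identity.
\end{proof}

In particular, the law of a product of independent columns is symmetric in their parameters. Let $Q_1,\dots,Q_{m-1}$ be independent columns with parameter $\alpha$, and put
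\[
r_a=e_1Q_aQ_{a+1}\cdots Q_{m-1},\qquad r_m=e_1,\qquad r(u)=\sum_{a=1}^mu_ar_a.
\]

\begin{definition}\label{gammadef}
Let $\beta=(\beta_1,\dots,\beta_{m-1})$ with $\beta_j>\alpha$. Let $X^{(j)}$ be independent $m\times m$ diagonal matrices with independent $\Gam(\beta_j-\alpha)$ entries. The \emph{gamma weights} are the row vector
\[
u^\beta=e_1\,(X^{(1)}+S)\cdots(X^{(m-1)}+S),
\]
where $e_1$ and $S$ now have size $m$. Its entries are positive, and its last entry is $1$. We also put
\[
g_\beta(\zeta)=\prod_{j=1}^{m-1}\frac{\Gamma(\alpha-\zeta)}{\Gamma(\beta_j-\zeta)}.
\]
\end{definition}

\begin{corollary}\label{cancel}
Let $Q^\beta$ be a product of $m-1$ independent columns with parameters $\beta_1,\dots,\beta_{m-1}$. If $u^\beta$, $Q^\beta$ and the $Q_a$ are independent, then $r(u^\beta)\,Q^\beta$ has the law of $r_1$.
\end{corollary}

\begin{proof}
Let $Q_B$ have parameter $\beta_j$, and let $X=X^{(j)}$. Use Lemma \ref{burke} to move $Q_B$ to the left through $Q_{m-1},\dots,Q_1$ in turn, with the variables $X_{m-1},\dots,X_1$. This produces independent columns $Q'_a$ with parameter $\alpha$ such that
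\[
(X_ar_a+r_{a+1})\,Q_B=e_1Q'_a\cdots Q'_{m-1}\qquad(a<m).
\]
Thus $r(u(X+S))\,Q_B$ has the law of $r(u)$ whenever $u_m=0$. Apply this for $j=m-1,\dots,1$.
\end{proof}

\subsection{Whittaker functions}
For a real triangular array $\mathbf b=(b^k_i)_{1\le i\le k\le\ell}$ and $z\in\mathbb C^\ell$, let
\[
W_z(\mathbf b)=\prod_{k=1}^\ell\exp\Big(z_k(|b^k|-|b^{k-1}|)-\sum_{i<k}\big(e^{b^{k-1}_i-b^k_i}+e^{b^k_{i+1}-b^{k-1}_i}\big)\Big).
\]
The Whittaker function $\Psi_z(b)$ is the integral of $W_z$ over all arrays with $b^\ell=b$. It is symmetric in $z$. It satisfies $|\Psi_z|\le\Psi_{\re z}$ and $\Psi_{z+s}(b)=e^{s|b|}\Psi_z(b)$ for scalar $s$. Put $\hat\varphi(z)=\int\varphi\,\Psi_{-z}\,db$. We use the following known facts; see \cite{COSZ,OSZ} and the references there, and \cite{GLO} for (W3).

\begin{enumerate}
\item[(W1)] (Plancherel theorem.) For real $s$, the map $\varphi\mapsto\hat\varphi$ is an isometry from $L^2(e^{-2s|b|}db)$ to the $L^2$ space of the measure $[dz]/\prod_{i\ne j}\Gamma(z_i-z_j)$ on $(s+\ii\R)^\ell$.

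\item[(W2)] (Stade's identity.) If $u>0$ and $\re z_j<\re w_i<\re\mu_k$ for all $i,j,k$, then
\[
\int\Psi_w\Psi_{-z}\,e^{-ue^{b_1}}db=u^{|z|-|w|}\prod_{i,j}\Gamma(w_i-z_j),\qquad
\int\Psi_w\Psi_{-\mu}\,e^{-e^{-b_\ell}}db=\prod_{i,j}\Gamma(\mu_i-w_j).
\]

\item[(W3)] (Baxter operator.) The kernel
\[
\Q_\alpha(b,b')=\exp\Big(-\alpha(|b'|-|b|)-\sum_{i\le\ell}e^{b_i-b'_i}-\sum_{i<\ell}e^{b'_{i+1}-b_i}\Big)
\]
has $\Psi_z$ as a right eigenfunction and $\Psi_{-z}$ as a left eigenfunction, with eigenvalue $\prod_j\Gamma(\alpha-z_j)$, when $\re z_j<\alpha$.

\item[(W4)] (Geometric RSK.) Take $\ell$ rows with parameters $w$, and let $H$ be a product of $\ell$ independent columns with parameters $\mu$. Define $\mathbf b$ by requiring that $\exp(b^k_1+\dots+b^k_l)$ be the minor of $H$ in rows $1,\dots,l$ and columns $k-l+1,\dots,k$. Then $\mathbf b$ has density
\[
\frac{\exp(-e^{-b^\ell_\ell})\,\Psi_{-\mu}(b^\ell)\,W_w(\mathbf b)}{\prod_{i,j}\Gamma(\mu_i-w_j)}.
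\]
When $H$ is multiplied on the right by further independent columns, $b^\ell$ is a Markov chain. A column with parameter $\alpha$ has transition density $\Q_\alpha(b,b')\Psi_w(b')/\big(\Psi_w(b)\prod_j\Gamma(\alpha-w_j)\big)$.
\end{enumerate}

Reflection in the antidiagonal preserves $b^\ell$ and reverses the order of the rows. So the last statement also holds for multiplication on the left. Note that $e^{b_1^\ell}=e_1He_\ell$.

\begin{lemma}\label{unique}
Suppose that $e^{-s|b|}\varphi\in L^2$, and that $\hat\varphi(\mu)$ converges absolutely and vanishes for all real $\mu$ near $(s,\dots,s)$. Then $\varphi=0$ almost everywhere.
\end{lemma}

\begin{proof}
Since $|\Psi_{-\mu}|\le\Psi_{-\re\mu}$, the function $\hat\varphi$ is holomorphic in a tube. So it vanishes on $(s+\ii\R)^\ell$, and (W1) applies.
\end{proof}

\subsection{Averaging}
Write $X_u$ for $X_\G$ with $G_a=u_a^\zeta\,\Gamma(\alpha-\zeta)^{m-a}$.

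\begin{proposition}\label{average}
Let $\lambda>0$ and $\beta_j>\alpha$. For $w,z\in\St^\ell$ with $\re w_i<\re z_j$ for all $i,j$,
\[
\EE\,X_{\lambda u^\beta}(w,z)=\Ca(w,z)\,\lambda^{|z|-|w|}\,\frac{g_\beta(z)}{g_\beta(w)}.
\]
\end{proposition}

\begin{proof}
First let $w,z\in\St^\ell$ be real, each with distinct entries, and with $w_i>z_j$. Consider $\ell$ rows with parameters $w$. Let $\tilde\Q_\alpha=\Q_\alpha/\prod_j\Gamma(\alpha-w_j)$, and let $E_u$ be multiplication by $\exp(-ue^{b_1})$. Put
\[
\varphi_u=E_{u_m}\tilde\Q_\alpha E_{u_{m-1}}\cdots\tilde\Q_\alpha E_{u_1}\Psi_w,
\]
so that $0\le\varphi_u\le\Psi_w$.

We first compute $\hat\varphi_u$. By (W2), $E_{u_1}\Psi_w$ lies in $L^2(e^{-2s|b|}db)$ for every $s<\min w_i$. The operator $\Q_\alpha$ is bounded on this space, by (W3) and the Schur test, and it multiplies transforms by $\prod_j\Gamma(\alpha-z_j)$. By Parseval's identity and (W2), for $\re z_j<s$,
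\[
\widehat{E_u\varphi}(z)=\int_{\re\gamma_i=s}[d\gamma]\;\hat\varphi(\gamma)\,u^{|z|-|\gamma|}\,\frac{\prod_{i,j}\Gamma(\gamma_i-z_j)}{\prod_{i\ne j}\Gamma(\gamma_i-\gamma_j)}.
\]
Iterate this, and use $\Gamma(x)=\Gamma(1+x)/x$, the Cauchy determinant and the identity
\[
\prod_{a=1}^m\br{\gamma^{a-1},\gamma^a}\Big/\prod_{a=1}^{m-1}\br{\gamma^a,\gamma^a}=\br{w,z}\prod_{a<a'}\br{\nu_a,\nu_{a'}}.
\]
The result is
\begin{equation}\label{phihat}
\hat\varphi_u(z)=\frac{X_u(w,z)}{\Ca(w,z)}\prod_{i,j}\Gamma(w_i-z_j).
\end{equation}

Now let $H$ be an independent product of $\ell$ columns with large parameters $\mu$, and let $p_\mu=e^{-e^{-b_\ell}}\Psi_{-\mu}/\prod\Gamma(\mu_i-w_j)$. By (W4),
\begin{align*}
\EE\exp\big(-r(\lambda u^\beta)Q^\beta He_\ell\big)&=\int p_\mu\;\tilde\Q_{\beta_1}\cdots\tilde\Q_{\beta_{m-1}}\,\EE\varphi_{\lambda u^\beta}\;db,\\
\EE\exp\big(-\lambda r_1He_\ell\big)&=\int p_\mu\;\tilde\Q_\alpha^{m-1}E_\lambda\Psi_w\;db.
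\end{align*}
The left-hand sides are equal by Corollary \ref{cancel}. The two functions integrated against $p_\mu$ are bounded by $\Psi_w$. Lemma \ref{unique} applies to their difference times $e^{-e^{-b_\ell}}$, whose square integrability follows from (W2). So the two functions are equal. Taking transforms and using \eqref{phihat} gives the stated identity for these real $w,z$.

If the $\beta_j$ are large enough, depending on $\ell$, then the entries of $u^\beta$ have enough positive and negative moments for the local bound in Proposition \ref{conn}. The identity then extends analytically to all $w,z$. For $\re w_i<\re z_j$, formula \eqref{connform} bounds $X_u$ by a power of $1+|u|$. Both sides are therefore holomorphic in $\re\beta_j>\alpha$, and the identity holds for all $\beta_j>\alpha$.
\end{proof}

\subsection{Completeness}

\begin{proposition}\label{total}
Let $D$ be continuous on $(0,\infty)^m$, with $|D(u)|\le\exp(C\log^{5/2}(2+|u|))$. Suppose that $\EE D(\lambda u^\beta)=0$ for all $\lambda>0$ and all $\beta_j>\alpha+2$. Then $D=0$.
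\end{proposition}

\begin{proof}
The case $m=1$ is trivial. Let $\ell=m-1$, fix $\lambda$, and regard $D(\lambda u^\beta)$ as a function of the first $\ell$ entries of $u^\beta$. These entries are polynomials in gamma variables, so $D$ has a finite second moment for all $\beta_j>\alpha$.

Take $\ell$ rows with parameter $\alpha$. The upper left $\ell\times\ell$ block of $\prod_j(X^{(j)}-S)$ is the inverse of a product $H$ of $\ell$ columns with parameters $\beta$. Cramer's rule and (W4) give
\[
u^\beta_k=|(H^{-1})_{1k}|=e^{-b^k_k}\qquad(1\le k\le\ell).
\]
Let $\varphi(b)=e^{-e^{-b_\ell}}\int D\,W_{(\alpha,\dots,\alpha)}$, integrated over arrays with $b^\ell=b$. The hypothesis says that $\hat\varphi(\beta)=0$. For large $s$, the Cauchy-Schwarz inequality bounds $\int\varphi^2e^{-2s|b|}db$ by a constant times the second moment of $D$ at $\beta_j=2s-\alpha$. By Lemma \ref{unique}, $\varphi=0$ almost everywhere.

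We now remove the row $b=b^\ell$. Fix $b_\ell$, and write $b'=b^{\ell-1}$. The function $D$ does not involve $b_1,\dots,b_{\ell-1}$. Up to a nonzero factor, $\varphi$ is
\[
\int\varphi'(b')\prod_{i<\ell}\exp\big(-e^{b'_i-b_i}-e^{b_{i+1}-b'_i}\big)\,db',
\]
where $\varphi'(b')$ is the integral of $D\,W_{(0,\dots,0)}$ over arrays of depth $\ell-1$ with last row $b'$. As a function of $e^{-b_1}$, this is a Laplace transform in $e^{b'_1}$. So the integral over $b_2',\dots,b'_{\ell-1}$ vanishes for almost every $b'_1$. With $b_1'$ fixed, the factor $\exp(-e^{b_2-b_1'})$ comes out of the integral, and what is left is a Laplace transform in $e^{b_2'}$. Continuing in this way shows that $\varphi'=0$ almost everywhere, for almost every $b_\ell$.

Repeating the argument for the rows $\ell-1,\dots,1$ gives $D=0$ almost everywhere on $\{u_m=\lambda\}$. Continuity completes the proof.
\end{proof}

\section{Fredholm determinants for gamma weights}\label{sec4}

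Let $U(u,v)$ denote the expectation in Theorem \ref{lines}. Let $u^\beta$ and $v^{\beta'}$ be independent gamma weights, of lengths $m$ and $n$. In this section we prove the following.

\begin{proposition}\label{fredprop}
Let $\lambda,\lambda'>0$ and $\beta_j,\beta'_j>\alpha+2$. For $\delta\le\delta_0(m,n)$,
\[
\EE\,U(\lambda u^\beta,\lambda'v^{\beta'})=\D\big[(\lambda\lambda')^\zeta\,g_\beta(\zeta)\,g_{\beta'}(\zeta)\,e^{t\zeta^3/6}\big].
\]
\end{proposition}

Our input is the one-point formula for the log-gamma polymer. Let $H$ be a product of $N$ independent columns with parameters $\alpha_i>\delta$, on $N$ rows with parameters $a_i<-\delta$. Assume $2\delta N>1+|\sum(\alpha_i+a_i)|$, so that the integrals in \eqref{Fred} converge absolutely. Then
\begin{equation}\label{LG}
\EE\exp(-\lambda\,e_1He_N)=\D\Big[\lambda^\zeta\prod_{i=1}^N\frac{\Gamma(\alpha_i-\zeta)}{\Gamma(\zeta-a_i)}\Big].
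\end{equation}
This is the Fredholm expansion of the formula in \cite[Section 4]{IMS}. The same determinant appears with sloped contours in \cite{BCFV,BCD}.

Gamma weights cancel columns with matching parameters, so \eqref{LG} gives the finite $N$ version of Proposition \ref{fredprop} at many special values of $\beta$. These values move to infinity with $N$, but there are enough of them to force the identity in the limit.

\subsection{The discrete model}\label{discrete}
Let $\theta=\sqrt{2N/t}$, and take $N$ rows with parameter $-\theta$. Let $M$ be a product of $N$ columns with parameter $\theta$. Let $r(u)$ be as in Section \ref{sec3}. Let $r'(v)$ be the column vector obtained by reversing and transposing an independent copy of it, with $n$ in place of $m$. Set
\[
U_N(u,v)=\EE\exp\big(-e^{2N\psi(\theta)}\,r(u)\,M\,r'(v)\big),\qquad
F_N(\zeta)=e^{2N\psi(\theta)\zeta}\Big(\frac{\Gamma(\theta-\zeta)}{\Gamma(\theta+\zeta)}\Big)^N.
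\]
By Proposition \ref{polymer} below, $U_N\to U$ pointwise. By Taylor expansion, $F_N(\zeta)\to e^{t\zeta^3/6}$.

Combine $\beta$ and $\beta'$ into one vector $\beta$ of length $p=m+n-2$, and write $g=(\lambda\lambda')^\zeta g_\beta g_{\beta'}$. We may assume $p\ge1$, since otherwise the proposition follows from \eqref{LG} and Lemma \ref{fredbound} below. Define
\[
\Delta_N(\beta)=\EE\,U_N(\lambda u^\beta,\lambda'v^{\beta'})-\D[gF_N].
\]
The first term extends holomorphically to $\re\beta_j>\alpha$, by using complex gamma densities.

\begin{lemma}\label{fredbound}
For large $N$, the function $\Delta_N$ is holomorphic for $\re\beta_j>\alpha+1$, $|\beta_j|<3\theta$, and there
\[
\log|\Delta_N(\beta)|\le C(1+\max_j|\beta_j|),
\]
with $C$ independent of $N$. For fixed $\beta$, we have $\D[gF_N]\to\D[ge^{t\zeta^3/6}]$.
\end{lemma}

\begin{proof}
For $\re s\ge1$, the complex $\Gam(s)$ density has total variation $\Gamma(\re s)/|\Gamma(s)|\le e^{\pi|\im s|/2}$. This bounds the first term of $\Delta_N$.

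For the second term, we use
\begin{equation}\label{gprod}
|\Gamma(x+\ii y)|=\Gamma(x)\prod_{k\ge0}\Big(1+\frac{y^2}{(x+k)^2}\Big)^{-1/2}\qquad(x>0).
\end{equation}
The function $h(x)=\log(1+y^2/x^2)$ is convex, so
\[
h(x-\delta)-h(x+\delta)\ge2\delta\big(h(x+\delta)-h(x+\delta+1)\big).
\]
Summing over $x=\theta+k$ gives
\[
|F_N(\delta+\ii y)|=|F_N(-\delta-\ii y)|^{-1}\le C\Big(1+\frac{y^2}{(\theta+1)^2}\Big)^{-\delta N}.
\]
On the lines $\re\zeta=\pm\delta$, the derivative of $\log|g|$ in $y$ is a sum of terms $\im(\psi(\alpha-\zeta)-\psi(\beta_j-\zeta))$. These are $O(\min(1,\theta/|y|))$. Hence
\[
|g(\pm\delta+\ii y)/g(\pm\delta)|^{\pm1}\le(1+|y|/\theta)^{C\theta}.
\]
Also $|g(\delta)/g(-\delta)|\le C(1+\max|\beta_j|)^{2\delta p}$, and $2\delta p\le1$. Since $N=t\theta^2/2$, it follows that for large $N$
\[
\Big|\frac{(gF_N)(\delta+\ii y')}{(gF_N)(-\delta+\ii y)}\Big|\le\frac{C(1+\max|\beta_j|)}{(1+y^2)(1+y'^2)}.
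\]
By Hadamard's inequality, the product of the two determinants in \eqref{Fred} is at most $(C\ell)^\ell$. This gives the bound, and dominated convergence gives the limit.
\end{proof}

\begin{lemma}\label{vanish}
For large $N$, $\Delta_N$ vanishes to order at least $K=\lfloor N/p\rfloor$ at $\beta=(\theta,\dots,\theta)$.
\end{lemma}

\begin{proof}
Give the columns of $M$ distinct parameters $\theta_1,\dots,\theta_N$ close to $\theta$, and replace $\Gamma(\theta-\zeta)^N$ by $\prod_i\Gamma(\theta_i-\zeta)$ in $F_N$. Suppose that $\beta_1,\dots,\beta_p$ are distinct members of this list. By Lemma \ref{burke}, we may reorder the columns of $M$ so that those with the parameters of $u^\beta$ come first and those with the parameters of $v^{\beta'}$ come last.

Apply Corollary \ref{cancel} at the left end, and its reflection at the right end. This shows that $r(u^\beta)Mr'(v^{\beta'})$ has the law of $e_1He_N$, where $H$ is $M$ with these $p$ parameters replaced by $\alpha$. The factor $g_\beta g_{\beta'}$ makes the same replacement in $F_N$. So the modified $\Delta_N$ vanishes at such $\beta$, by \eqref{LG}.

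Choose $p$ disjoint sets of $K$ parameters each. The modified $\Delta_N$ vanishes on their product, and so do its divided differences. Letting all $\theta_i\to\theta$ gives $\partial_{\beta_1}^{k_1}\cdots\partial_{\beta_p}^{k_p}\Delta_N(\theta,\dots,\theta)=0$ whenever every $k_j<K$.
\end{proof}

\subsection{Proof of Proposition \ref{fredprop}}
Fix real $\beta_j>\alpha+2$, and let $\rho=1+1/\theta$. Consider
\[
\phi(s)=\Delta_N\big(\beta(s)\big),\qquad\beta_j(s)=\theta+s(\beta_j-\theta),\qquad|s|\le\rho.
\]
For large $N$, on this disc, $\re\beta_j(s)>\alpha+1$, $|\beta_j(s)|<3\theta$ and $|\beta_j(s)|\le C+\theta|s-1|$. By Lemma \ref{fredbound},
\[
\log|\phi(\rho e^{\ii\omega})|\le C(1+\theta|\omega|)\qquad(|\omega|\le\pi).
\]
By Lemma \ref{vanish}, $\phi(s)/s^K$ is holomorphic. The Poisson kernel of the disc at the point $s=1$ is at most $C\theta/(1+\theta^2\omega^2)$. Subharmonicity of $\log|\phi(s)/s^K|$ therefore gives
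\[
\log|\Delta_N(\beta)|=\log|\phi(1)|\le-K\log\rho+C\log\theta\le-c\theta+C\log\theta.
\]
Thus $\Delta_N(\beta)\to0$. The first term of $\Delta_N$ converges to $\EE\,U(\lambda u^\beta,\lambda'v^{\beta'})$ by bounded convergence. The second converges by Lemma \ref{fredbound}. \qed

\section{Proofs of the main results}\label{sec5}

\subsection{O'Connell-Yor initial data}\label{linesec}

\begin{proof}[Proof of Theorem \ref{lines}]
Let $V(u,v)$ be the series in the theorem. Its lists are admissible with arbitrarily small width, so Corollary \ref{conv} applies for every $t>0$. The bound in part (1) of that corollary is integrable against gamma weights. We may therefore average \eqref{V} term by term. Proposition \ref{average}, identity \eqref{trig} and $\Ca(z,w)=(-1)^\ell\Ca(w,z)$ give
\[
\EE\,V(\lambda u^\beta,\lambda'v^{\beta'})=\D\big[(\lambda\lambda')^\zeta g_\beta g_{\beta'}e^{t\zeta^3/6}\big].
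\]
By Proposition \ref{fredprop}, $U$ has the same averages. The difference $D=U-V$ is continuous, and satisfies the growth bound of Corollary \ref{conv}. Apply Proposition \ref{total} first to the function $u\mapsto\EE D(u,\lambda'v^{\beta'})$, and then to $v\mapsto D(u,v)$. This gives $U=V$. The statement about vanishing weights follows from Corollary \ref{conv}(3) and the continuity of $U$.
\end{proof}

\subsection{Deterministic initial data}\label{wedgesec}
Put $\tilde f_k=e^{k\psi(\alpha)}f_k$ and $\tilde f'_k=e^{k\psi(\alpha)}f'_k$.

\begin{lemma}\label{delta}
Fix $L>0$. As $\alpha\to\infty$, uniformly over $k,k'\le L\alpha$,
\[
\EE\Big|\iint\tilde f_k(dx)\,\tilde f'_{k'}(dy)\,\Z(x,y)-\Z\big(\tfrac k\alpha,\tfrac{k'}\alpha\big)\Big|\to0.
\]
\end{lemma}

\begin{proof}
Let $\varrho=\alpha-\frac12$. Since $e^{\psi(\alpha)}=\varrho\,(1+O(\alpha^{-2}))$, we may replace $\tilde f_k$ by $\varrho^kf_k$. The mean of this measure is the law of the $k$-th jump time of a Poisson process of rate $\varrho$, which concentrates at $k/\alpha$. The map $(x,y)\mapsto\Z(x,y)$ is bounded and continuous in $L^1$, and $\Z$ is independent of the measures. So it suffices to show that the total mass of $\varrho^kf_k$ tends to $1$ in $L^2$.

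Its second moment is $\EE e^T$, where $T$ is the time for which two independent such Poisson processes agree at a level below $k$. Each spell of agreement is exponential with rate $2\varrho$. The number of spells is at most the number $Y$ of visits to $0$ of a simple random walk within $2k$ steps, and $\mathbb P(Y>j)\le(1-c/\sqrt k)^j$. Hence $1\le\EE e^T\le\EE(1-1/2\varrho)^{-Y}$, which tends to $1$ because $\sqrt k/\varrho\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
By Theorem \ref{lines}, $V(\G^\alpha,\G'^\alpha)$ is the Laplace functional of the measure $\sum_kf([\frac k\alpha,\frac{k+1}\alpha))\tilde f_k$, tested against the corresponding measure for $g$. Apply Lemma \ref{delta} and the $L^1$ continuity of $\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wedge}]
Apply Corollary \ref{general} to $f=\sum u_a\delta_{x_a}$ and $g=\sum v_b\delta_{y_b}$. For large $\alpha$ the lists have lengths $m$ and $n$. Up to constants, $G^\alpha_a=u_a^\zeta H_a^\alpha$ with
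\[
H^\alpha_a(\zeta)=\Big(e^{\psi(\alpha)\zeta}\,\frac{\Gamma(\alpha-\zeta)}{\Gamma(\alpha)}\Big)^{k_a},\qquad k_a=\lfloor\alpha x_a\rfloor.
\]
As $\alpha\to\infty$, we have $H_a^\alpha(\zeta)\to e^{x_a\zeta^2/2}$ locally uniformly. By \eqref{gprod}, for $\zeta=x+\ii y\in\St$ and $k\ge2$,
\[
\exp\big(-\tfrac12k\,\psi'(\alpha-1)\,y^2\big)\le\Big|\frac{\Gamma(\alpha-\zeta)}{\Gamma(\alpha-x)}\Big|^k\le\frac1{1+\frac12k\,\psi'(\alpha+1)\,y^2}.
\]
Since $\alpha\psi'(\alpha\pm1)\to1$, for any $\epsilon>0$ and all large $\alpha$ the list $\G^\alpha$ is admissible with width $x_1+\epsilon$, with a constant independent of $\alpha$. The same holds for $\G'^\alpha$ with width $y_1+\epsilon$.

Choose $\epsilon$ with $t\delta>x_1+y_1+2\epsilon$. By Corollary \ref{conv}(2), we may compute $V(\G^\alpha,\G'^\alpha)$ on the lines $\re\zeta=\pm\delta$. The bounds in the proofs of Proposition \ref{bound} and Corollary \ref{conv} are then uniform in $\alpha$. Dominated convergence in \eqref{connform} and \eqref{V} gives $V(\G^\alpha,\G'^\alpha)\to V(\G,\G')$. The bound on the $\ell$-th term is Corollary \ref{conv}(1).
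\end{proof}

\section{Appendix}\label{app}

We record the intermediate disorder limit \cite{AKQ} in the form used in Section \ref{discrete}.

\begin{proposition}\label{polymer}
For fixed $m,n,\alpha,u,v$, we have $U_N(u,v)\to U(u,v)$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Let $\tau=e^{\psi(\theta)}=(\theta-\frac12)\big(1+\frac1{24\theta^2}+O(\theta^{-3})\big)$. Define
\[
f^N=\sum_{i\ge0}\tau^i\,r(u)_{1+i}\,\delta_{i/\theta},\qquad
g^N=\sum_{j\ge0}\tau^j\,r'(v)_{N-j}\,\delta_{j/\theta},\qquad
\Z^N\big(\tfrac i\theta,\tfrac j\theta\big)=\tau^{2N-i-j}M_{1+i,N-j}.
\]
These three objects are independent, and $\tau^{2N}r(u)Mr'(v)=\iint f^Ng^N\Z^N$.

If $A\sim\Gam(\alpha+\theta)$, then $\log(\tau/A)$ has mean $-\alpha/\theta+O(\theta^{-2})$ and variance $1/\theta+O(\theta^{-2})$. Each of the $k$ columns in $r_{m-k}$ contributes a factor $1/\tau\sim1/\theta$ and a sum over the row where the path leaves it. So $f^N$ is a Riemann sum for $f$, with the Brownian motions replaced by random walks. By Donsker's theorem it converges in law to $f$ on compact sets. Since $\EE(\tau/A)\le1-c/\theta$, its mean has uniform exponential tails. Thus $f^N\to f$ and $g^N\to g$ in law, as finite measures.

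If $A\sim\Gam(2\theta)$, write $1/A=(1+\eta)/(2\theta-1)$. Then $\EE\eta=0$, $\EE\eta^2=1/(2\theta-2)$, and $\theta^2\EE\eta^4$ is bounded. For $i+j<N$,
\[
\Z^N\big(\tfrac i\theta,\tfrac j\theta\big)=\frac{\theta-\frac12}2\Big(\frac\tau{\theta-\frac12}\Big)^{2N-i-j}\,\mathrm E\Big[\prod(1+\eta);\ \text{the walk ends at the prescribed site}\Big].
\]
Here $\mathrm E$ averages over a simple random walk with $2N-2-i-j$ steps, the product runs over the sites it visits, and the prescribed displacement is $i+j$. Since $2N=t\theta^2$, the local central limit theorem shows that $\EE\Z^N$ is uniformly bounded, and converges locally uniformly to $e^{t/24}$ times the heat kernel.

Expand the product as a polynomial in the $\eta$'s. The coefficients are products of random walk transition probabilities. After diffusive rescaling they converge in $L^2$ to the chaos kernels of $\Z$, locally uniformly in the endpoints, and their squared norms are uniformly summable \cite{AKQ}. The noise strength is $1$, because $2\theta\,\EE\eta^2\to1$. The convergence theorem for polynomial chaos with triangular arrays \cite[Theorem 2.3]{CSZ} now gives
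\[
\iint\Z^N\,d\mu_N\to\iint\Z\,d\mu\quad\text{in law},
\]
whenever deterministic lattice measures $\mu_N$, supported in a fixed compact set, converge weakly to $\mu$. The bound on $\EE\Z^N$ removes the restriction on the support. Conditioning on $(f^N,g^N)$ in a Skorokhod coupling completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKQ} T.~Alberts, K.~Khanin, J.~Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. {\it Ann. Probab.} {\bf 42}, 2014.

\bibitem{ACQ} G.~Amir, I.~Corwin, J.~Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. {\it Comm. Pure Appl. Math.} {\bf 64}, 2011.

\bibitem{BCD} G.~Barraquand, I.~Corwin, E.~Dimitrov. Fluctuations of the log-gamma polymer free energy with general parameters and slopes. {\it Probab. Theory Related Fields} {\bf 181}, 2021.

\bibitem{BCF} A.~Borodin, I.~Corwin, P.~L.~Ferrari. Free energy fluctuations for directed polymers in random media in $1+1$ dimension. {\it Comm. Pure Appl. Math.} {\bf 67}, 2014.

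\bibitem{BCFV} A.~Borodin, I.~Corwin, P.~L.~Ferrari, B.~Vet\H{o}. Height fluctuations for the stationary KPZ equation. {\it Math. Phys. Anal. Geom.} {\bf 18}, 2015.

\bibitem{BCPS} A.~Borodin, I.~Corwin, L.~Petrov, T.~Sasamoto. Spectral theory for the $q$-Boson particle system. {\it Compos. Math.} {\bf 151}, 2015.

\bibitem{CLD} P.~Calabrese, P.~Le Doussal. An exact solution for the KPZ equation with flat initial conditions. {\it Phys. Rev. Lett.} {\bf 106}, 2011.

\bibitem{CDR} P.~Calabrese, P.~Le Doussal, A.~Rosso. Free-energy distribution of the directed polymer at high temperature. {\it Europhys. Lett.} {\bf 90}, 2010.

\bibitem{CSZ} F.~Caravenna, R.~Sun, N.~Zygouras. Polynomial chaos and scaling limits of disordered systems. {\it J. Eur. Math. Soc.} {\bf 19}, 2017.

\bibitem{COSZ} I.~Corwin, N.~O'Connell, T.~Sepp\"al\"ainen, N.~Zygouras. Tropical combinatorics and Whittaker functions. {\it Duke Math. J.} {\bf 163}, 2014.

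\bibitem{CQ} I.~Corwin, J.~Quastel. Crossover distributions at the edge of the rarefaction fan. {\it Ann. Probab.} {\bf 41}, 2013.

\bibitem{CQR} I.~Corwin, J.~Quastel, D.~Remenik. Renormalization fixed point of the KPZ universality class. {\it J. Stat. Phys.} {\bf 160}, 2015.

\bibitem{CSS} I.~Corwin, T.~Sepp\"al\"ainen, H.~Shen. The strict-weak lattice polymer. {\it J. Stat. Phys.} {\bf 160}, 2015.

\bibitem{Dim} E.~Dimitrov. Two-point convergence of the stochastic six-vertex model to the Airy process. {\it Comm. Math. Phys.} {\bf 398}, 2023.

\bibitem{Dot} V.~Dotsenko. Bethe ansatz derivation of the Tracy-Widom distribution for one-dimensional directed polymers. {\it Europhys. Lett.} {\bf 90}, 2010.

\bibitem{GLO} A.~Gerasimov, D.~Lebedev, S.~Oblezin. Baxter operator and Archimedean Hecke algebra. {\it Comm. Math. Phys.} {\bf 284}, 2008.

\bibitem{HO} G.~J.~Heckman, E.~M.~Opdam. Yang's system of particles and Hecke algebras. {\it Ann. of Math.} {\bf 145}, 1997.

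\bibitem{IMS} T.~Imamura, M.~Mucciconi, T.~Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.

\bibitem{ISS} T.~Imamura, T.~Sasamoto, H.~Spohn. On the equal time two-point distribution of the one-dimensional KPZ equation by replica. arXiv:1305.1217.

\bibitem{MQR} K.~Matetski, J.~Quastel, D.~Remenik. The KPZ fixed point. {\it Acta Math.} {\bf 227}, 2021.

\bibitem{NZ} V.-L.~Nguyen, N.~Zygouras. Variants of geometric RSK, geometric PNG, and the multipoint distribution of the log-gamma polymer. {\it Int. Math. Res. Not.}, 2017.

\bibitem{OO} N.~O'Connell, J.~Ortmann. Tracy-Widom asymptotics for a random polymer model with gamma-distributed weights. {\it Electron. J. Probab.} {\bf 20}, 2015.

\bibitem{OSZ} N.~O'Connell, T.~Sepp\"al\"ainen, N.~Zygouras. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. {\it Invent. Math.} {\bf 197}, 2014.

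\bibitem{OY} N.~O'Connell, M.~Yor. Brownian analogues of Burke's theorem. {\it Stochastic Process. Appl.} {\bf 96}, 2001.

\bibitem{PS} S.~Prolhac, H.~Spohn. Two-point generating function of the free energy for a directed polymer in a random medium. {\it J. Stat. Mech.} P01031, 2011.

\bibitem{QS} J.~Quastel, S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. {\it J. Amer. Math. Soc.} {\bf 36}, 2023.

\bibitem{Rah} M.~Rahman. A new Fredholm kernel for the KPZ fixed point. arXiv:2612.21993.

\bibitem{SS} T.~Sasamoto, H.~Spohn. One-dimensional Kardar-Parisi-Zhang equation: an exact solution and its universality. {\it Phys. Rev. Lett.} {\bf 104}, 2010.

\bibitem{Sep} T.~Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. {\it Ann. Probab.} {\bf 40}, 2012.

\bibitem{Vir} B.~Vir\'ag. The heat and the landscape I. arXiv:2008.07241.

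\end{thebibliography}
\end{document}
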